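\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^N}
\newcommand{\Hy}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\Nb}{\mathcal N}
\newcommand{\ee}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\sca}[1]{\langle #1\rangle}
\newcommand{\ddt}{\tfrac{\mathrm d}{\mathrm d\tau}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ancient solutions of critical fast diffusion]{Classification of finite-energy ancient solutions of critical fractional fast diffusion and applications to multi-bubble stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

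\begin{abstract}
For $0<s\le1$, we classify the finite-energy ancient solutions of
$$\partial_tu+(-\Delta)^su^{\frac{N-2s}{N+2s}}=0,$$
that is, of the Yamabe flow on the sphere and of its fractional analogue. Backward in time, every such solution splits into finitely many bubbles. It is uniquely determined by the centers, scales and amplitudes of these bubbles at one early time, and all weakly interacting choices with amplitudes near one occur. In particular, every two-bubble solution is radial up to a M\"obius map. As an application, we show that the defect in the Euler--Lagrange equation of the Sobolev inequality controls the distance to the ancient solutions linearly, with sharp asymptotic constant $\frac{4s}{N+2s+2}$, for any number of bubbles and in every dimension $N\ge2$ with $N>2s$.
\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge2$, $0<s\le1$ and $N>2s$. This paper concerns the critical fast diffusion equation
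\begin{equation}\label{fde}
\partial_tu+(-\Delta)^su^m=0\quad\text{on }\R^N,\qquad m:=\frac1p,\quad p:=\frac{N+2s}{N-2s}.
\end{equation}
It is tied to the sharp Sobolev inequality
$$Q(v):=\frac{\|v\|_{\dot H^s}^2}{\|v\|_{L^{p+1}}^2}\ge S .$$
By \cite{Lieb,CLO}, the optimizers are the multiples of the \emph{bubbles}
$$U[z,\lambda](x)=c_{N,s}\Big(\frac{\lambda}{1+\lambda^2|x-z|^2}\Big)^{\frac{N-2s}2},$$
which are also the only positive solutions in $\dot H^s$ of $(-\Delta)^sU=U^p$. Each bubble yields a solution of \eqref{fde} that vanishes at a time $\bar T$, namely
\begin{equation}\label{round}
u(t)=\big((1-m)(\bar T-t)\big)^{\frac1{1-m}}\,U[z,\lambda]^p .
\end{equation}

By a \emph{solution} we always mean one for which $u^m/U[0,1]$ becomes, under stereographic projection, a smooth positive function on $\Sp$, also smooth in time. Then $u^{4/(N+2s)}|\mathrm dx|^2$ is a metric on $\Sp$. Up to a constant factor in time, \eqref{fde} is the Yamabe flow if $s=1$, and the fractional Yamabe flow of \cite{JX1} if $s<1$. A solution is \emph{ancient} if it exists for all sufficiently negative $t$. It has \emph{finite energy} if $Q(u^m(t))$ stays bounded as $t\to-\infty$. By \eqref{volume} below, this holds if and only if the volume $\int u^{m+1}$ is $O(|t|^{N/2s})$, as it is for \eqref{round}.

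\subsection{Ancient solutions of the critical fast diffusion equation}

Forward in time, every solution approaches one of the form \eqref{round}; see \cite{Ye,dPS} for $s=1$ and \cite{JX1} for $s<1$. Convergence rates were obtained in \cite{CFM,DK}, and the sharp rate in \cite{KY}.

Much less is known backward in time. For the Ricci flow on $\mathbb S^2$, the ancient solutions were classified by Daskalopoulos, Hamilton and Sesum \cite{DHS}. For the Yamabe flow with $N\ge3$, the literature consists of constructions. The solutions of King \cite{King} and of \cite{DdPKS} develop long cylindrical regions and have infinite energy. Daskalopoulos, del Pino and Sesum \cite{DdPS} constructed radial solutions of finite energy which resemble a tower of spheres joined by thin necks. We also recall a recent gluing construction of non-radial examples by H.~Chen, S.~Kim and M.~Musso, which we have not been able to consult. We know of no uniqueness or symmetry theorem for solutions with several bubbles, and of no such solution for $s<1$.

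Our main result determines all ancient solutions of finite energy. It is new also for $s=1$. Ancient gradient flows issuing from a \emph{smooth} critical point are parametrized by Choi and Mantoulidis \cite{CM}, and invariant manifolds for fast diffusion near a smooth profile are built in \cite{CS}. Here the backward limit is a critical point at infinity in the sense of Bahri \cite{Bahri}. The metrics degenerate, and the bubbles may form arbitrary towers and clusters.

\subsection{Stability of critical points near several bubbles}

Let $\Gamma(v):=\|(-\Delta)^sv-v^p\|_{\dot H^{-s}}$. Near one bubble, $\Gamma$ controls the distance to the bubbles linearly \cite{CFM}. De Nitti and K\"onig \cite{DK} showed that the sharp asymptotic constant is
$$\gamma:=\frac{4s}{N+2s+2},$$
and asked for the analogue near $k\ge2$ bubbles. For the distance to sums of bubbles, even linear control fails when $N\ge6s$; see \cite{FG,DSW,CKW}. We show that the one-bubble theorem, with the same constant, holds for every $k$ once sums of bubbles are replaced by the time slices of ancient solutions. A linear estimate around a corrected sum of bubbles, without a sharp constant, is part of the method of \cite{DSW,CKW}.

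\subsection{Outline of the paper}

Section \ref{sec:main} contains the statements. Section \ref{sec:static} collects estimates for functions close to $k$ bubbles, in the tradition of \cite{Bahri,FG}. The classification is proved in Section \ref{sec:class}, and the applications in Section \ref{sec:stab}.

Uniqueness rests on a conformally invariant cone inequality for the difference of two solutions (Lemma \ref{lm:cone}), which needs no information on the relative position of the bubbles beyond their weak interaction. The idea of such inequalities comes from backward uniqueness \cite{BT} and inertial manifolds \cite{MS}. The curvature estimate of Lemma \ref{lm:curv} adapts arguments from \cite{SS,Brendle,JX3}.

\subsection*{Notation}
We set $A:=(-\Delta)^s$, $n:=\frac N{2s}=\frac{p+1}{p-1}$, $\alpha:=N-2s$ and $v^p:=|v|^{p-1}v$. The norm and scalar product of $\dot H^s(\R^N)$ are $\|\cdot\|$ and $\sca{\cdot,\cdot}$, and $\|\cdot\|_r$ is the $L^r$ norm. Constants, including those in $\lesssim$ and $\asymp$, depend on $N$, $s$ and the number $k$ of bubbles, unless stated otherwise.

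\section{Main results}\label{sec:main}

\subsection{Classification of ancient solutions}

The substitution
\begin{equation}\label{change}
u(t)=e^{-\tau}w(\tau)^p,\qquad t=-\tfrac1{1-m}e^{-(1-m)\tau},
\end{equation}
turns \eqref{fde} into
\begin{equation}\label{flow}
\partial_\tau w^p+Aw=w^p .
\end{equation}
We call $w$ ancient, or of finite energy, when $u$ is. Translations in $\tau$ correspond to the scaling symmetry of \eqref{fde}. Put
$$J(v):=\tfrac12\|v\|^2-\tfrac1{p+1}\|v\|_{p+1}^{p+1},\qquad J_0:=J(U[0,1])=\tfrac sNS^n,\qquad \hat v:=A^{-1}v^p .$$
Then $\nabla J(v)=v-\hat v$ and $\Gamma(v)=\|v-\hat v\|$, and \eqref{flow} reads $\partial_\tau\hat w=\hat w-w$.

We regard $\xi=(z,\lambda)$ as a point of the hyperbolic space $\Hy=\Hy^{N+1}$, with metric $\lambda^2|\mathrm dz|^2+\lambda^{-2}\mathrm d\lambda^2$ and distance $d$, and write $U_\xi=U[z,\lambda]$. The M\"obius group acts unitarily on $\dot H^s$ and isometrically on $\Hy$. It preserves \eqref{flow}, and $g\cdot U_\xi=U_{g\xi}$. Hence $\sca{U_\xi,U_{\xi'}}=\Phi(d(\xi,\xi'))$ for a function $\Phi$, which decays like $e^{-\alpha d/2}$.

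For $\theta=(\xi,b)\in\Hy^k\times\R^k$, define
$$\sigma_\xi:=\sum_iU_{\xi_i},\qquad\Sigma_\theta:=\sum_ib_iU_{\xi_i},\qquad \E(\xi):=\sum_{i<j}\Phi(d(\xi_i,\xi_j)),\qquad\ee(\theta):=\E(\xi)+\sum_i(b_i-1)^2 .$$
The functions close to $k$ weakly interacting bubbles form the sets
$$\Nb_\delta:=\{v\in\dot H^s:\ \|v-\sigma_\xi\|\le\delta\text{ for some }\xi\in\Hy^k\text{ with }\E(\xi)\le\delta\}.$$
We use the following form of Struwe's compactness theorem \cite{Struwe,Gerard}; see \cite[Theorem A]{CKW}.

\begin{lemma}[Qualitative stability]\label{lm:struwe}
Let $v_j\ge0$ be bounded in $\dot H^s$ with $\Gamma(v_j)\to0$. Along a subsequence, there are an integer $k\ge0$ and $\delta_j\to0$ such that $v_j\in\Nb_{\delta_j}$. In particular, $\|v_j\|^2\to kS^n$.
\end{lemma}

For $v\in\Nb_\delta$ with $\delta$ small, let $\Pi(v)=\theta$ be the parameter with $\ee(\theta)$ small that minimizes
$$\|\hat v-\Sigma_\theta\|=\Big\|v^p-\sum_ib_iU_{\xi_i}^p\Big\|_{\dot H^{-s}}.$$
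By Lemma \ref{lm:param}, it is unique up to relabeling the bubbles. We identify parameters that differ by a relabeling.

\begin{theorem}[Backward asymptotics]\label{th:asy}
Let $w$ be an ancient solution of finite energy. There is an integer $k\ge1$, called its \emph{level}, such that
$$J(w(\tau))\to kJ_0\quad\text{and}\quad Q(w(\tau))\to k^{2s/N}S\qquad\text{as }\tau\to-\infty .$$
For every $\delta>0$, we have $w(\tau)\in\Nb_\delta$ for all sufficiently negative $\tau$.

If $k=1$, then $u$ is of the form \eqref{round}. If $k\ge2$, the parameters $(\xi(\tau),b(\tau))=\Pi(w(\tau))$ satisfy
\begin{equation}\label{ode}
c_*\dot\xi=\nabla\E(\xi)+o(\E(\xi))+O(\Gamma(w)^2),\qquad c_*:=\frac{p\alpha^2S^n}{4(N+1)},
\end{equation}
where $\Gamma(w)^2$ is integrable near $-\infty$. Moreover $\E(\xi(\tau))\asymp|\tau|^{-1}$, that is,
$$\min_{i\ne j}d(\xi_i,\xi_j)=\tfrac2{N-2s}\log|\tau|+O(1).$$
For $k=2$, we have $|\tau|\,\E(\xi(\tau))\to\frac{pS^n}{2(N+1)}$.
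\end{theorem}

The next theorem is our main result. It says that the solutions of level $k$ form a family with exactly $k(N+2)$ parameters.

\begin{theorem}[Classification]\label{th:class}
For every $k\ge1$ there are $\delta_0,\eps_0>0$ with the following properties.
\begin{itemize}
\item[(i)] For every $\theta=(\xi,b)$ with $\ee(\theta)<\eps_0$, there is exactly one ancient solution $w_\theta$ of level $k$ on $(-\infty,0]$ such that $w_\theta(0)\in\Nb_{\delta_0}$ and $\Pi(w_\theta(0))=\theta$.
\item[(ii)] We have $\|w_\theta(0)-\sigma_\xi\|^2\lesssim\ee(\theta)$, and the map $\theta\mapsto w_\theta(0)^p\in\dot H^{-s}$ is locally bi-Lipschitz.
\item[(iii)] If $w$ is any ancient solution of level $k$ and $\tau_0$ is sufficiently negative, then $w(\tau_0+\cdot)=w_\theta$ with $\theta=\Pi(w(\tau_0))$.
\end{itemize}
\end{theorem}

\begin{corollary}[Symmetry and the two-bubble case]\label{cor:sym}
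\leavevmode
\begin{itemize}
\item[(i)] If $2\le k\le N+1$, every solution of level $k$ is, after a M\"obius transformation, radial in the last $N+2-k$ variables. In particular, solutions of level $2$ are radial.
\item[(ii)] For $k\ge3$, there are solutions of level $k$ that no M\"obius transformation makes radial. For $k\ge N+2$, there are some with no M\"obius symmetry at all.
\item[(iii)] Up to M\"obius transformations, time translations and scaling, exactly one solution of \eqref{fde} of level $2$ has a M\"obius symmetry exchanging its two bubbles. Uncountably many have none.
\end{itemize}
\end{corollary}

For $s=1$, part (iii) is a uniqueness theorem for the symmetric two-sphere solution of \cite{DdPS}.

\subsection{Application to stability near several bubbles}

Let $\mathcal A_k$ be the set of the values $w(0)$ of all ancient solutions of level $k$ on $(-\infty,0]$. It is M\"obius invariant, and $\mathcal A_1$ consists of the positive multiples of bubbles.

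\begin{theorem}[Sharp linear stability]\label{th:stab}
Let $k\ge1$, $v\in\Nb_\delta$ and $w:=w_{\Pi(v)}(0)$. Then, as $\delta\to0$,
\begin{equation}\label{pyth}
\Gamma(v)^2\ge(1-o(1))\big(\gamma^2\|v-w\|^2+\Gamma(w)^2\big).
\end{equation}
In particular $\Gamma(v)\ge(\gamma-o(1))\dist(v,\mathcal A_k)$, and here $\gamma$ is optimal for every $k$. Moreover, $\Gamma(v)\gtrsim\dist(v,\mathcal A_k)$ for all $v\ge0$ with $(k-\frac12)S^n\le\|v\|^2\le(k+\frac12)S^n$.
\end{theorem}

The ancient solutions also describe every solution that lingers near $k$ bubbles. The limiting rate below is the one found in \cite{KY} for $k=1$.

\begin{theorem}[Exponential tracking]\label{th:track}
Let $k\ge1$ and $0<\kappa<\kappa_{N,s}:=\frac{4s}{N-2s+2}$. There is $\delta>0$ such that the following holds. If $1\le L<\infty$ and a solution $v$ of \eqref{flow} stays in $\Nb_\delta$ on $[0,L]$, then some ancient solution $w$ of level $k$ satisfies
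$$\|v(\tau)^p-w(\tau)^p\|_{\dot H^{-s}}\le e^{-\kappa\tau}\qquad\text{for }1\le\tau\le L .$$
\end{theorem}

\begin{remark}[What remains open]
We do not treat ancient solutions of infinite energy. For $k\ge3$, we do not determine the possible limiting arrangements of the bubbles under \eqref{ode}; for a study of a related system, see \cite{KM}. Theorem \ref{th:stab} concerns the distance to $\mathcal A_k$, and does not give the best constant for the distance to sums of bubbles.
\end{remark}

\section{Estimates for functions close to several bubbles}\label{sec:static}

Let $Z_\xi^0,\dots,Z_\xi^N$ be the derivatives of $U_\xi$ along the orthonormal frame $\lambda\partial_\lambda,\lambda^{-1}\partial_{z_1},\dots,\lambda^{-1}\partial_{z_N}$. In stereographic coordinates $\omega\in\Sp$ adapted to $\xi$, the measure $U_\xi^{p+1}\mathrm dx$ is uniform with mass $S^n$, and $Z^l_\xi=\frac\alpha2\omega_lU_\xi$. Thus $U_\xi,Z^0_\xi,\dots,Z^N_\xi$ are orthogonal, and
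$$|Z_\xi^l|\lesssim U_\xi,\qquad AZ_\xi^l=pU_\xi^{p-1}Z_\xi^l,\qquad\|Z^l_\xi\|^2=c_*.$$
If $d=d(\xi,\xi')$, then after a rotation $U_{\xi'}=(\cosh d-\omega_0\sinh d)^{-\alpha/2}U_\xi$. Since $\cosh d-\omega_0\sinh d\ge\frac12e^d(1-\omega_0)$, we get
\begin{equation}\label{basic}
\int U_\xi^{p+1-\beta}U_{\xi'}^\beta\le C_\beta\, e^{-\alpha\beta d/2}\qquad\text{for }0<\beta<\tfrac{p+1}2 .
\end{equation}
The same formula and dominated convergence give $|\Phi'|\le\frac\alpha2\Phi$ and
\begin{equation}\label{Phi}
e^{\alpha d/2}\Phi(d)\to c>0,\qquad\Phi'(d)/\Phi(d)\to-\tfrac\alpha2\qquad\text{as }d\to\infty.
\end{equation}

For $\xi\in\Hy^k$ we abbreviate $U_i=U_{\xi_i}$, $Z_i^l=Z_{\xi_i}^l$, $\sigma=\sigma_\xi$ and $\E=\E(\xi)$. Let $T_\xi$ be the span of all $U_i$ and $Z_i^l$, let $P$ be the orthogonal projection onto $T_\xi$, and let $P^\perp=1-P$. Scalar products between spanning functions of different bubbles are $O(\E)$. We write $\partial_i^l$ for the derivative in $\xi_i$ along the $l$-th vector of the frame. Finally, fix $\nu$ with $\frac12<\nu<\min\{1,\frac{p+1}4\}$.

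\begin{lemma}[Interactions]\label{lm:inter}
As $\ee(\theta)\to0$, the following hold.
\begin{itemize}
\item[(a)] The functions $\Sigma_\theta^p-\sum_ib_i^pU_i^p$ and $(\sigma^{p-1}-U_i^{p-1})U_i$ are $O(\E^\nu)$ in $L^{(p+1)/p}$. Also, $\sigma^{p-1}-\sum_iU_i^{p-1}=o(1)$ in $L^n$.
\item[(b)] $kJ_0-J(\Sigma_\theta)\asymp\ee(\theta)$.
\item[(c)] $\sca{\nabla J(\sigma),Z_i^l}=-\partial_i^l\E+O(\E^{2\nu})$.
\item[(d)] $|\nabla\E|\asymp\E$.
\end{itemize}
\end{lemma}

\begin{proof}
The case $k=1$ is immediate, so let $k\ge2$. At each point, let $U_*\ge U_{**}$ be the two largest of the values $U_i$. By \eqref{basic},
$$\int U_*^{p+1-\beta}U_{**}^\beta\lesssim\E^\beta\qquad\text{for fixed }0<\beta<\tfrac{p+1}2.$$
The first two functions in (a) are $O(U_*^{p-1}U_{**})=O(U_*^{p-\nu}U_{**}^\nu)$. The third is $O(U_*^{p-2}U_{**}+U_{**}^{p-1})$. This proves (a).

Next, expand around the largest bubble at each point. This shows that both
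$$\Sigma_\theta^{p+1}-\sum_i(b_iU_i)^{p+1}-(p+1)\sum_{i\ne j}(b_iU_i)^pb_jU_j\qquad\text{and}\qquad\Big(\sigma^p-\sum_jU_j^p-pU_i^{p-1}\sum_{j\ne i}U_j\Big)U_i$$
are $O(U_*^{p-1}U_{**}^2+U_*U_{**}^p)=O(U_*^{p+1-2\nu}U_{**}^{2\nu})$. The first bound gives
$$J(\Sigma_\theta)=kJ_0-\tfrac{p-1}2S^n\sum_i(b_i-1)^2-\E+o(\ee(\theta)),$$
which is (b). The second gives (c), because $p\int U_i^{p-1}Z_i^lU_j=\partial_i^l\sca{U_i,U_j}$.

The upper bound in (d) is clear. For the lower bound, suppose that $\xi_1,\xi_2$ is a closest pair. Keep $\xi_1$ fixed and move all other points radially away from it at unit speed. Each $d(\xi_1,\xi_j)$ grows at rate one. No other distance decreases, because $d(\xi_1,\cdot)$ is convex along geodesics. By \eqref{Phi}, the derivative of $\E$ in this direction is at most $\Phi'(d(\xi_1,\xi_2))\le-c\E$.
\end{proof}

For $0\le a\in L^n$, define $K_av:=A^{-1}(av)$. This is a compact self-adjoint operator on $\dot H^s$, with $\sca{K_av,v}=\int av^2$, and $\|K_a-K_{a'}\|\lesssim\|a-a'\|_n$.

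For a single bubble and $a=pU_\xi^{p-1}$, its spectrum is known \cite{CFW,DK}. It equals $p$ on $U_\xi$ and $1$ on the $Z_\xi^l$. On the orthogonal complement of these functions, its largest eigenvalue is $1-\gamma$, with eigenfunctions $Y$ satisfying $|Y|\lesssim U_\xi$.

\begin{lemma}[Spectral gap]\label{lm:gap}
As $\E+\|a-p\sigma^{p-1}\|_n\to0$, we have $\|K_a-\tilde K\|\to0$. Here $\tilde K$ is a self-adjoint operator, depending only on $\xi$, such that
\begin{itemize}
\item $\tilde K=p$ on the span of the $U_i$;
\item $\tilde K=1$ on the orthogonal complement of this span within $T_\xi$;
\item $0\le\tilde K\le1-\gamma$ on $T_\xi^\perp$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lm:inter}(a), $K_a=\sum_iK_i+o(1)$, where $K_i:=K_{pU_i^{p-1}}$. Write $K_i=pP_i^0+P_i^1+K_i'$, where $P_i^0$ and $P_i^1$ are the first two eigenprojections and $0\le K_i'\le1-\gamma$.

Each of these pieces is the conjugate of a fixed compact operator by the translation and dilation $g_i$ that corresponds to $\xi_i$. For $i\ne j$, the operators $g_i^{-1}g_j$ tend weakly to zero as $\E\to0$. So the product of two pieces with different indices tends to zero in norm.

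It follows that $\|\sum_iK_i'\|^r\le k(1-\gamma)^r+o(1)$ for each fixed $r\in\mathbb N$. Hence $\|\sum_iK_i'\|\le1-\gamma+o(1)$. It also follows that $\sum_iK_i'$ is $o(1)$ on $T_\xi$, and that $\sum_iP_i^0$ and $\sum_iP_i^1$ are $o(1)$-close to the projections onto the two stated subspaces of $T_\xi$. On $T_\xi^\perp$ we take for $\tilde K$ the compression of $\sum_iK_i'$, multiplied by a factor $1-o(1)$.
\end{proof}

\begin{lemma}[Choice of parameters]\label{lm:param}
There is $\eps_1>0$ such that, for $\delta$ small and $v\in\Nb_\delta$, the function $\|\hat v-\Sigma_\theta\|$ has a unique minimizer $\theta=\Pi(v)$ in $\{\ee\le\eps_1\}$, up to relabeling. The map $\hat v\mapsto\theta$ is locally smooth, with bounded derivative, and it sends $\Sigma_{\theta'}$ to $\theta'$. Moreover, $\hat v-\Sigma_\theta\perp T_\xi$, and $\ee(\theta)+\|v-\sigma_\xi\|=o(1)$ as $\delta\to0$.
\end{lemma}

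\begin{proof}
Let $\xi^0$ be as in the definition of $\Nb_\delta$. By Lemma \ref{lm:inter}(a), $\|\hat v-\sigma_{\xi^0}\|=o(1)$.

The derivatives of $\theta\mapsto\Sigma_\theta$ are bounded uniformly in $\xi$, by M\"obius invariance. The Gram matrix of the first derivatives is close to a fixed positive diagonal matrix. So $\|\hat v-\Sigma_\theta\|^2$ is uniformly convex on a ball of fixed radius $r_0$ around $(\xi^0,1,\dots,1)$. Its minimum on this ball is attained at distance $o(1)$ from the center.

Now suppose that $\ee(\theta)\le\eps_1$ and $\|\hat v-\Sigma_\theta\|=o(1)$. Pairing with $U_{\xi_i^0}$ gives
$$\sum_jb_j\Phi(d(\xi_j,\xi_i^0))=\Phi(0)+o(1).$$
All but at most one of the $\xi_j$ are far from $\xi_i^0$, and $\Phi(d)<\Phi(0)$ for $d>0$. So for $\eps_1$ small, a relabeling of $\theta$ lies in the ball. The remaining claims follow from the implicit function theorem.
\end{proof}

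\begin{lemma}[Energy and gradient]\label{lm:energy}
Let $\delta$ be small, $v\in\Nb_\delta$, $\theta=(\xi,b)=\Pi(v)$, $\rho:=v-\sigma$ and $\Gamma:=\Gamma(v)$. Then
\begin{gather}
J(v)\ge kJ_0-C\ee(\theta)+c\|\rho\|^2,\label{Jlow}\\
\|\rho\|+\|\hat v-\Sigma_\theta\|+\sum_i|b_i-1|\lesssim\Gamma+\E^\nu,\label{rho}\\
\sca{\nabla J(v),Z_i^l}=-\partial_i^l\E+O(\E^{2\nu}+\Gamma^2).\label{force}
\end{gather}
\end{lemma}

\begin{proof}
Lemmas \ref{lm:inter}(a) and \ref{lm:gap} give
\begin{equation}\label{lin}
\hat v-\sigma=\tilde K\rho+O(\E^\nu)+o(\|\rho\|).
\end{equation}
Since $P(\hat v-\sigma)=\Sigma_\theta-\sigma$, this yields $\|P\rho\|\le C\ee(\theta)^{1/2}+o(\|\rho\|)$. Taylor's formula gives
$$J(v)\ge J(\sigma)-C\E^\nu\|\rho\|+\tfrac\gamma2\|P^\perp\rho\|^2-\tfrac{p-1}2\|P\rho\|^2-o(\|\rho\|^2).$$
Together with Lemma \ref{lm:inter}(b), this proves \eqref{Jlow}.

By \eqref{lin}, $\|(1-\tilde K)\rho\|\le\Gamma+C\E^\nu+o(\|\rho\|)$. The component of $\rho$ in the kernel of $1-\tilde K$ is controlled, up to $o(\|\rho\|)$, by
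$$\sca{\rho,Z_i^l}=\sca{v-\hat v,Z_i^l}+\sca{\Sigma_\theta-\sigma,Z_i^l}=O(\Gamma+\E).$$
This bounds $\rho$, and hence $\hat v-\sigma$. The two orthogonal components of $\hat v-\sigma$ are $\Sigma_\theta-\sigma$ and $\hat v-\Sigma_\theta$, so \eqref{rho} follows.

Finally,
$$\sca{\nabla J(v)-\nabla J(\sigma),Z_i^l}=p\int(U_i^{p-1}-\sigma^{p-1})Z_i^l\rho-\int(v^p-\sigma^p-p\sigma^{p-1}\rho)Z_i^l .$$
The first integral is $O(\E^\nu\|\rho\|)$. The second integrand is $O(\sigma^{p-1}\rho^2+|\rho|^{p+1})$, because $|Z_i^l|\lesssim\sigma$. Now \eqref{force} follows from \eqref{rho} and Lemma \ref{lm:inter}(c).
\end{proof}

\section{Proof of the classification of ancient solutions}\label{sec:class}

For pointwise statements and Lebesgue norms that are not conformally invariant, we transfer $w$ to $\Sp$. There $A$ is the conformal Laplacian if $s=1$. If $s<1$, it is a positive constant plus the singular integral operator with kernel $c|\omega-\omega'|^{-N-2s}$. In both cases $A^{-1}$ has the kernel $c|\omega-\omega'|^{-\alpha}$.

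We use two standard facts; see \cite{Ye,dPS} for $s=1$ and \cite{JX1,JX2} for $s<1$.
\begin{itemize}
\item[(F1)] A smooth positive datum on $\Sp$ generates a unique solution, which exists until its volume reaches zero.
\item[(F2)] Suppose a solution is bounded above, bounded away from zero, and bounded in a H\"older norm on $\Sp\times[\tau-1,\tau]$. Then all its derivatives are bounded on $\Sp\times[\tau-\frac12,\tau]$ in terms of these bounds.
\end{itemize}

For a solution $w$ of \eqref{flow}, set
$$R:=w^{-p}Aw,\qquad h:=\partial_\tau\log w^p=1-R,\qquad V:=\int w^{p+1},\qquad M_q:=\int|h|^qw^{p+1}.$$
Direct differentiation gives
\begin{equation}\label{mono}
\ddt J(w)=-mM_2,\qquad\ddt V=(1+m)(V-\|w\|^2),\qquad\ddt\log Q(w)=-\frac{2m}{\|w\|^2}\int(R-\bar R)^2w^{p+1},
\end{equation}
where $\bar R:=\|w\|^2/V$. In the original variables,
\begin{equation}\label{volume}
\tfrac{\mathrm d}{\mathrm dt}\Big(\int u^{m+1}\Big)^{1/n}=-(1-m)\,Q(u^m).
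\end{equation}

As long as $V$ is bounded, the Sobolev and H\"older inequalities give $\Gamma(w)^2\lesssim M_2$. Also, $\Gamma(w)=\|\partial_\tau\hat w\|$ and $\sca{\partial_\tau\hat w,\partial_\tau w}\ge0$. Differentiating $\partial_\tau\hat w=\hat w-w$ therefore shows that
\begin{equation}\label{Gamma}
\Gamma(w(\tau))\le e^{\tau-\tau'}\Gamma(w(\tau'))\qquad\text{for }\tau'\le\tau .
\end{equation}

We shall also need continuous dependence on the data. If the data converge smoothly, comparison with the solutions $cu(c^{m-1}t)$, with $c$ near $1$, shows that the solutions converge uniformly on compact time intervals. By the second identity in \eqref{mono}, the time averages of $J(w)$ converge too. Since $J(w)$ is monotone and converges at the initial time, it converges locally uniformly.

\begin{lemma}[Confinement by the energy]\label{lm:conf}
For every $\delta>0$ there is $\eta>0$ with the following property. If a solution on $[\tau_0,\tau_1]$ satisfies $w(\tau_0)\in\Nb_\eta$ and $J(w(\tau_1))\ge kJ_0-\eta$, then it stays in $\Nb_\delta$ on $[\tau_0,\tau_1]$.
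\end{lemma}

\begin{proof}
As $\eta\to0$, we have $\Gamma(w(\tau_0))=o(1)$ and $J(w)=kJ_0+o(1)$ on the whole interval. Hence $\int_{\tau_0}^{\tau_1}M_2=o(1)$. As long as $\|w\|^2\le(k+1)S^n$, \eqref{Gamma} gives $\Gamma(w)=o(1)$, and therefore
$$\tfrac sN\|w\|^2=J(w)-\tfrac1{p+1}\sca{\nabla J(w),w}=\tfrac sNkS^n+o(1).$$
So the bound on $\|w\|$ persists on the whole interval, and Lemma \ref{lm:struwe} applies.
\end{proof}

\begin{lemma}[Curvature estimate]\label{lm:curv}
Let $2\le q<\infty$. If a solution stays in $\Nb_\delta$ on $[\tau-1,\tau]$, then $M_q(\tau)=o(1)$ as $\delta\to0$.
\end{lemma}

\begin{proof}
We may take $\tau=0$. Then $V$ is bounded on $[-1,0]$, and $\int_{-1}^0M_2=o(1)$ by \eqref{mono}.

\textbf{Step 1:} \emph{The equation for $h$.} Let $\mathcal Lf:=w^{-p}(A(wf)-fAw)$ and $\mathcal D(f,g):=\int g\,(\mathcal Lf)\,w^{p+1}$. If $s=1$, then $\mathcal D(f,g)=\int w^2\nabla f\cdot\nabla g$. If $s<1$, then
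$$\mathcal D(f,g)=c\iint\frac{(f(\omega)-f(\omega'))(g(\omega)-g(\omega'))}{|\omega-\omega'|^{N+2s}}\,w(\omega)w(\omega').$$
Differentiating $hw^p=w^p-Aw$ gives
\begin{equation}\label{heq}
\partial_\tau h=-m\mathcal Lh+(1-m)h(1-h).
\end{equation}
By the maximum principle, $h(\tau)\le(1-e^{-(1-m)(\tau+1)})^{-1}$. Using $1+m=n(1-m)$, we also find
\begin{equation}\label{Mq}
\dot M_q=-qm\,\mathcal D(h,|h|^{q-2}h)+(1-m)\Big(qM_q+(n-q)\int|h|^qh\,w^{p+1}\Big).
\end{equation}
Recall that $\mathcal D(h,|h|^{q-2}h)\ge\frac{4(q-1)}{q^2}\mathcal D(|h|^{q/2},|h|^{q/2})$.

\textbf{Step 2:} \emph{Reaching the exponent $n$.} Let $2\le q<n$ and $\tau_1>-1$. On $[\tau_1,0]$, the upper bound for $h$ turns \eqref{Mq} into
$$\dot M_q+cM_{q+1}\le CM_q,$$
with constants depending also on $q$ and $\tau_1$. Suppose that $\int_{\tau_1}^0M_q=o(1)$ for every $\tau_1>-1$. Integrating from a time at which $M_q=o(1)$, we find that the same holds for $M_{q+1}$. After finitely many steps, H\"older's inequality shows that it holds for the exponent $q_0:=\max\{2,n\}$.

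\textbf{Step 3:} \emph{Higher exponents.} Let $q\ge q_0$ and $\chi:=\frac n{n-1}=\frac{p+1}2$. We have
$$\mathcal D(f,f)+\int Rf^2w^{p+1}=\|wf\|^2\ge S\|wf\|_{p+1}^2.$$
Taking $f=|h|^{q/2}$ in this inequality and inserting it into \eqref{Mq}, we obtain
$$\dot M_q+cM_{q\chi}^{1/\chi}\le CM_q+CM_{q+1},\qquad\text{where }M_{q+1}\le M_n^{1/n}M_{q\chi}^{1/\chi}.$$
While $M_q$ is below a fixed threshold, $M_n$ is small and the last term can be absorbed. So if $M_q(\tau')=o(1)$, Gronwall's lemma gives
$$\sup_{[\tau',0]}M_q+\int_{\tau'}^0M_{q\chi}^{1/\chi}=o(1).$$
In particular, $M_{q\chi}=o(1)$ at a slightly later time. Iterating from $q_0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:asy}]
\textbf{Step 1:} \emph{Quantization.} By \eqref{mono}, $Q(w(\tau))$ has a limit $Q_-\in[S,\infty)$ as $\tau\to-\infty$. By \eqref{change} and \eqref{volume}, $V^{1/n}\to Q_-$. Hence $\|w\|^2\to Q_-^n$ and $J(w)\to\frac sNQ_-^n$.

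It follows that $M_2$ and $\Gamma(w)^2$ are integrable near $-\infty$. By \eqref{Gamma}, $\Gamma(w(\tau))\to0$. Lemma \ref{lm:struwe} now shows that $Q_-^n=kS^n$ for some integer $k\ge1$, and that $w(\tau)\in\Nb_\delta$ for very negative $\tau$.

If $k=1$, then $Q\equiv S$. So $w(\tau)$ is a multiple of a bubble, and $R$ is constant in space by \eqref{mono}. Thus only the multiple changes with time, which gives \eqref{round}.

\textbf{Step 2:} \emph{Motion of the parameters.} Consider any solution in $\Nb_\delta$, and write $\hat w=\Sigma_\theta+r$ with $\theta=\Pi(w)$. Let $X$ be one of the $U_i$ or $Z_i^l$. Differentiating $\sca{r,X}=0$ gives
$$\sca{\partial_\tau\Sigma_\theta,X}=-\sca{\nabla J(w),X}+O(\|r\|\,|\dot\theta|).$$
The Gram matrix is diagonal up to $O(\E)$, so
\begin{equation}\label{speed}
|\dot\theta|\lesssim\Gamma(w).
\end{equation}
Now take $X=Z_i^l$ and use \eqref{rho}, \eqref{force} and \eqref{speed}. This gives $c_*\dot\xi=\nabla\E+O(\E^{2\nu}+\Gamma(w)^2)$, which implies \eqref{ode}.

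\textbf{Step 3:} \emph{The rate.} Let $k\ge2$. By \eqref{ode} and Lemma \ref{lm:inter}(d),
$$\ddt\log\E=g\E+f,\qquad g=\frac{|\nabla\E|^2}{c_*\E^2}+o(1)\asymp1,$$
with $f$ integrable near $-\infty$. So the function $\E^{-1}\exp\int_{-\infty}^\tau f$ has derivative $-(1+o(1))g$. This proves $\E\asymp|\tau|^{-1}$. For $k=2$, \eqref{Phi} gives $g\to\alpha^2/(2c_*)$, and the stated limit follows.
\end{proof}

Theorem \ref{th:asy} and Lemma \ref{lm:conf} have the following consequence, which we use repeatedly. For ancient solutions of level $k$,
\begin{equation}\label{past}
w(0)\in\Nb_\delta\quad\Longrightarrow\quad w(\tau)\in\Nb_{o(1)}\ \text{ for all }\tau\le0,
\end{equation}
where $o(1)\to0$ as $\delta\to0$, uniformly in $w$ and $\tau$.

We come to the key estimate. Fix $0<\kappa<\kappa_{N,s}=\frac\gamma{1-\gamma}$ and put $\Lambda:=1+\kappa$, so that $\Lambda(1-\gamma)<1<\Lambda$. For two solutions $w_1,w_2$, define
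$$\varphi:=w_1-w_2,\qquad\psi:=\hat w_1-\hat w_2,\qquad F:=\sca{\psi,\varphi}-\Lambda\|\psi\|^2 .$$
Since $\partial_\tau\psi=\psi-\varphi$,
\begin{equation}\label{psi}
\ddt\|\psi\|^2=-2\kappa\|\psi\|^2-2F .
\end{equation}

\begin{lemma}[Cone inequality]\label{lm:cone}
There are $\delta,\delta',c,C>0$, depending also on $\kappa$, such that the following holds at time $\tau$ whenever $w_1$ and $w_2$ stay in $\Nb_\delta$ on $[\tau-1,\tau]$.
\begin{itemize}
\item[(a)] If $F\ge0$, then $\|\varphi\|+\|\psi\|\le C(\Gamma(w_1)+\Gamma(w_2))\le\delta'/2$.
\item[(b)] If $\|\varphi\|\le\delta'$, then $\dot F+2\kappa F\le-c\|\varphi\|^2$.
\item[(c)] If $\|\varphi\|\le\delta'$, then $F\ge c\|\psi\|^2-C\|P\psi\|^2$, where $P$ is the projection belonging to $\Pi(w_1)$.
\end{itemize}
\end{lemma}

\begin{proof}
We first prove (b) and (c) for all sufficiently small $\delta$ and $\delta'$. Let
$$a:=p\int_0^1w_\vartheta^{p-1}\,\mathrm d\vartheta,\qquad w_\vartheta:=\vartheta w_1+(1-\vartheta)w_2.$$
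Then $A\psi=a\varphi$, that is, $\psi=K_a\varphi$. Lemma \ref{lm:gap} applies to $K_a$, since $w_1$ and $w_2$ are close to the same $\sigma$.

We have $\sca{\psi,\varphi}=\int(A\psi)^2/a$, so
$$\ddt\sca{\psi,\varphi}=2\sca{\varphi,\psi-\varphi}-\int(\partial_\tau a)\varphi^2.$$
Subtracting $\Lambda\,\ddt\|\psi\|^2=2\Lambda\sca{\psi,\psi-\varphi}$, and writing $\psi-\varphi=-(\varphi-\Lambda\psi)-\kappa\psi$, we obtain the identity
\begin{equation}\label{Fid}
\dot F+2\kappa F=-2\|(1-\Lambda K_a)\varphi\|^2-\int(\partial_\tau a)\varphi^2 .
\end{equation}
The number $1/\Lambda$ lies in the spectral gap $(1-\gamma,1)$ of $\tilde K$. Hence $\|(1-\Lambda K_a)\varphi\|\ge c\|\varphi\|$.

It remains to estimate
$$\partial_\tau a=(p-1)\int_0^1w_\vartheta^{p-2}\big(\vartheta h_1w_1+(1-\vartheta)h_2w_2\big)\,\mathrm d\vartheta .$$
If $p\le2$, then $|\partial_\tau a|\lesssim|h_1|w_1^{p-1}+|h_2|w_2^{p-1}$. If $p>2$, H\"older's inequality gives $\|\partial_\tau a\|_n\lesssim\|h_1w_1\|_{p+1}+\|h_2w_2\|_{p+1}$. In both cases $\|\partial_\tau a\|_n=o(1)$, by Lemma \ref{lm:curv} with $q=n$ or $q=p+1$. So the last term in \eqref{Fid} is $o(\|\varphi\|^2)$, which proves (b).

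For (c), expand $\int a(\varphi-\Lambda\psi)^2\ge0$ and use $\int a\varphi\psi=\|\psi\|^2$. This gives
$$F\ge\Lambda\big(\|\psi\|^2-\Lambda\sca{K_a\psi,\psi}\big),$$
and (c) follows from Lemma \ref{lm:gap}.

Finally, $\|\varphi-\psi\|\le\Gamma(w_1)+\Gamma(w_2)$. If $F\ge0$, then $\kappa\|\psi\|^2\le\sca{\psi,\varphi-\psi}$, so $\kappa\|\psi\|\le\|\varphi-\psi\|$. This proves (a), after we fix $\delta'$ and decrease $\delta$.
\end{proof}

By (a), (b) and continuity, the condition $F\ge0$ propagates backward in time, and so does the inequality
\begin{equation}\label{back}
F(\tau)\ge e^{2\kappa(\tau_1-\tau)}F(\tau_1)\qquad\text{for }\tau\le\tau_1,\text{ provided }F(\tau_1)\ge0,
\end{equation}
for as long as the hypothesis of the lemma holds. Suppose now that both solutions stay in $\Nb_\delta$ on $(-\infty,0]$. Then $F$ is bounded, so \eqref{back} excludes $F>0$. Together with \eqref{psi}, we conclude that
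\begin{equation}\label{anc}
F(\tau)\le0\quad\text{and}\quad\|\psi(\tau)\|\le e^{\kappa|\tau|}\|\psi(0)\|\qquad\text{for all }\tau\le0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:class}]
\textbf{Step 1:} \emph{Uniqueness and Lipschitz dependence.} Take $\kappa=\kappa_{N,s}/2$. Let $w_1,w_2$ be ancient solutions of level $k$ with $w_i(0)\in\Nb_{\delta_0}$, and put $\theta_i:=\Pi(w_i(0))$. For $\delta_0$ small, \eqref{past} shows that \eqref{anc} holds.

If $\theta_1$ and $\theta_2$ are close, then $\|\varphi(0)\|\le\delta'$ by Lemma \ref{lm:param}. So Lemma \ref{lm:cone}(c) gives $\|\psi(0)\|\lesssim\|P_1\psi(0)\|$, where $P_i$ is the projection belonging to $\theta_i$. Write $\hat w_i(0)=\Sigma_{\theta_i}+r_i$, with $P_ir_i=0$. Then
$$P_1\psi(0)=P_1(\Sigma_{\theta_1}-\Sigma_{\theta_2})-(P_1-P_2)r_2=O(\dist(\theta_1,\theta_2)).$$
Hence $\|\psi(0)\|\lesssim\dist(\theta_1,\theta_2)$. The reverse inequality is contained in Lemma \ref{lm:param}. If $\theta_1=\theta_2$, then $\psi(0)=0$, and \eqref{anc} gives $w_1\equiv w_2$.

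This proves uniqueness in (i) and the bi-Lipschitz property in (ii). The estimate in (ii) follows from \eqref{Jlow}, because $J(w(0))\le kJ_0$. Part (iii) follows from Theorem \ref{th:asy} and uniqueness. It remains to prove existence.

\textbf{Step 2:} \emph{A stopped flow.} For $\theta=(\xi,b)$ with $\ee(\theta)$ small, let $v^\theta$ be the solution of \eqref{flow} with
$$v^\theta(0)=\sum_ib_i^{1/p}U_{\xi_i}.$$
By Lemma \ref{lm:inter}(b), there is $C_1$ such that $J(v^\theta(0))\le kJ_0-2\ee(\theta)/C_1$. Let $\eta>0$ be small and $\mathcal O:=\{\ee<C_1\eta\}\subset\Hy^k\times\R^k$. In Steps 2--4, $o(1)$ refers to $\eta\to0$.

For $\theta\in\overline{\mathcal O}$, let $\ell(\theta)\in[0,\infty]$ be the first time at which $J(v^\theta)\le kJ_0-\eta$. Note that $\ell=0$ on $\partial\mathcal O$. By Lemma \ref{lm:conf} and (F1), the solution $v^\theta$ exists and stays in $\Nb_{o(1)}$ until time $\ell(\theta)$. No stationary solution has energy $kJ_0-\eta$, so $J(v^\theta)$ crosses this level with negative derivative. Therefore $\min\{L,\ell(\theta)\}$ is continuous in $(L,\theta)\in[0,\infty)\times\overline{\mathcal O}$. We define
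$$\Psi_L(\theta):=\Pi\big(v^\theta(\min\{L,\ell(\theta)\})\big).$$

By Lemmas \ref{lm:inter}(a) and \ref{lm:param}, one labeling of $\Psi_0(\theta)$ satisfies
\begin{equation}\label{Psi0}
\dist(\Psi_0(\theta),\theta)\lesssim\E^\nu=o(\ee(\theta)^{1/2}).
\end{equation}
We continue this labeling in $L$. Relabelings act freely on the set where $\ee$ is small, so by homotopy lifting $\Psi$ becomes a continuous map from $[0,\infty)\times\overline{\mathcal O}$ into $\Hy^k\times\R^k\cong\R^{k(N+2)}$. By \eqref{speed} and \eqref{Psi0},
\begin{equation}\label{disp}
\dist(\Psi_L(\theta),\theta)\le1+L .
\end{equation}

\textbf{Step 3:} \emph{Hitting a prescribed parameter.} Let $\ee(\theta^*)<\eps_0:=c_1\eta$, with $c_1$ a small constant, and fix $L>0$. Consider the bounded open set $\mathcal O':=\mathcal O\cap B(\theta^*,L+2)$. Deform the identity into $\Psi_0$ along geodesics, and then into $\Psi_L$ through the maps $\Psi_{L'}$ with $0\le L'\le L$.

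This homotopy avoids $\theta^*$ on $\partial\mathcal O'$. On the boundary of the ball, this follows from \eqref{Psi0} and \eqref{disp}. On $\partial\mathcal O$ we have $\Psi_{L'}=\Psi_0$, and \eqref{Psi0} together with $|\Phi'|\le\frac\alpha2\Phi$ keeps $\ee\ge C_1\eta/2$ along the homotopy. By invariance of the Brouwer degree, there is $\theta\in\mathcal O'$ with $\Psi_L(\theta)=\theta^*$.

For this $\theta$, inequality \eqref{Jlow} shows that the energy at time $\min\{L,\ell(\theta)\}$ is at least $kJ_0-C\eps_0>kJ_0-\eta$. So $\ell(\theta)>L$. Thus $w^L:=v^\theta(L+\cdot)$ is a solution on $[-L,0]$ with
\begin{equation}\label{approx}
w^L(\tau)\in\Nb_{o(1)},\qquad kJ_0-\eta\le J(w^L(\tau))\le kJ_0,\qquad\Pi(w^L(0))=\theta^*.
\end{equation}
Moreover $Aw^L\ge0$, because $h\le1$ holds initially and is preserved by \eqref{heq}.

\textbf{Step 4:} \emph{Letting $L\to\infty$.} Fix $L_0$, and let $L\ge L_0+1$, $\tau\in[-L_0,0]$ and $w=w^L(\tau)$. Constants may now depend on $\theta^*$ and $L_0$, but not on $L$.

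By \eqref{speed}, the parameters $\Pi(w)$ lie in a fixed compact set, so the corresponding $\sigma$ is bounded on $\Sp$. We have
$$Aw=(1-h)w^p\le2^p\sigma^p+Ww,\qquad W:=2^{p-1}|w-\sigma|^{p-1}+|h|w^{p-1}.$$
By Lemmas \ref{lm:param} and \ref{lm:curv}, $\|W\|_n=o(1)$. Let $r:=2p(n+1)$. The Hardy--Littlewood--Sobolev inequality gives
$$\|A^{-1}(Ww)\|_r\le C(N,s)\|W\|_n\|w\|_r.$$
Hence $\|w\|_r\le C$, provided $\eta$ is small in terms of $N$, $s$ and $k$ only. By the Cauchy--Schwarz inequality and Lemma \ref{lm:curv} with $q=2(n+1)$, the function $hw^p$ is bounded in $L^{n+1}$.

So both $Aw$ and $\partial_\tau w^p$ are bounded in $L^{n+1}$. Since $n+1>N/2s$, the first bound controls a H\"older norm of $w$ in space. Interpolating with the second controls a H\"older norm in space and time. From $Aw\ge0$ we get the lower bound
$$w\ge c\int_{\Sp}Aw=c'\int_{\Sp}w\ge c'\,V\,\|w\|_\infty^{-p}.$$
By (F2), a subsequence of $w^L$ converges smoothly, locally in time, to a solution on $(-\infty,0]$. By \eqref{approx}, the limit has finite energy and level $k$. If $\eta$ is small, its value at $\tau=0$ lies in $\Nb_{\delta_0}$ and has parameter $\theta^*$.
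\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
The sets $\Nb_\delta$ and the map $\Pi$ are compatible with the M\"obius group. So uniqueness in Theorem \ref{th:class} gives $g\cdot w_\theta=w_{g\theta}$. Hence the symmetries of $w_\theta$ are exactly the isometries of $\Hy$ that preserve the set $\{(\xi_i,b_i)\}$. They persist at later times by (F1).

(i) The points $\xi_1,\dots,\xi_k$ lie in a totally geodesic subspace of dimension $k-1$. An isometry moves this subspace to $\{z\in\R^{k-2}\times\{0\}\}$. It is then fixed pointwise by the orthogonal group of the last $N+2-k$ variables.

(ii) Choose distinct $b_i$, so that every symmetry fixes each $\xi_i$. The fixed set of $O(N)$ in $\Hy$ is a geodesic. So for the first claim it suffices to choose the $\xi_i$ not on a geodesic. For the second, choose them not in a hyperplane.

(iii) Up to M\"obius maps, $w_\theta$ is determined by $(d,b_1,b_2)$, where $d=d(\xi_1,\xi_2)$. It has a symmetry exchanging the bubbles if and only if $b_1=b_2=:b$. Such solutions correspond to the points of the connected open planar set
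$$X:=\{(d,b):\ \Phi(d)+2(b-1)^2<\eps_0\}.$$
Call two points of $X$ equivalent if the associated solutions of \eqref{fde} are related by the symmetries in the statement. We claim that each class is open.

Let $u$ belong to a point of $X$, and let $t_0$ be the time corresponding to $\tau=0$. For $(c,t)$ near $(1,t_0)$, the function $cu(t)$ is the value at $t_0$ of an equivalent solution. Taking its parameters defines a continuous map $(c,t)\mapsto(d,b)\in X$.

This map is injective. Indeed, $(d,b)$ determines the Sobolev quotient and the volume. The quotient determines $t$: by \eqref{mono} it decreases strictly, since $u^m$ is not a multiple of a bubble. The volume then determines $c$. By invariance of domain, the class is open. Since $X$ is connected, there is only one class.

In the three-dimensional region of all $(d,b_1,b_2)$, each class is a countable union of smooth images of open sets of pairs $(c,t)$. So each class has measure zero, and there are uncountably many.
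\end{proof}

\section{Sharp stability and tracking near several bubbles}\label{sec:stab}

We first show that $\mathcal A_k$ is almost tangent to $T_\xi$.

\begin{lemma}[Tangency]\label{lm:tangent}
Let $w_1,w_2$ be ancient solutions of level $k$ with $\|w_i(0)-\sigma_\xi\|\le\delta$ and $\E(\xi)\le\delta$. Then, as $\delta\to0$,
$$\|P^\perp\psi(0)\|=o(1)\|\psi(0)\|\qquad\text{and}\qquad\|P^\perp\nabla J(w_1(0))\|=o(1)\,\Gamma(w_1(0)).$$
\end{lemma}

\begin{proof}
Take $\kappa=\kappa_{N,s}/2$ and fix $L>0$. By \eqref{past}, $\|\partial_\tau\hat w_i\|=\Gamma(w_i)=o(1)$ for $\tau\le0$. So both solutions stay $o(1)$-close to $\sigma_\xi$ on $[-L,0]$. There Lemma \ref{lm:gap} gives $\psi=\tilde K\varphi+o(\|\varphi\|)$, with $\tilde K$ and $P$ independent of time. On $T_\xi^\perp$ we have $\tilde K\ge(1-\gamma)^{-1}\tilde K^2$. Therefore
$$\ddt\|P^\perp\psi\|^2=2\|P^\perp\psi\|^2-2\sca{P^\perp\psi,P^\perp\varphi}\le-2\kappa_{N,s}\|P^\perp\psi\|^2+o(1)\|\varphi\|^2 .$$

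By \eqref{anc} and $\sca{\psi,\varphi}\ge0$, we have $|F|\le\Lambda\|\psi\|^2\le\Lambda e^{2\kappa L}\|\psi(0)\|^2$ on $[-L,0]$. Integrating Lemma \ref{lm:cone}(b) thus gives $\int_{-L}^0\|\varphi\|^2\le C_L\|\psi(0)\|^2$. Using \eqref{anc} once more at $\tau=-L$, we find
$$\|P^\perp\psi(0)\|^2\le\big(e^{-\kappa_{N,s}L}+o(1)C_L\big)\|\psi(0)\|^2 .$$
Letting $\delta\to0$ and then $L\to\infty$ proves the first claim.

For the second claim, apply the first to $w_2=w_1(\cdot-\eps)$, divide by $\eps$, and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stab}]
\textbf{Step 1:} \emph{The inequality.} Put $\varphi:=v-w$ and $\psi:=\hat v-\hat w$. By Lemma \ref{lm:param} and Theorem \ref{th:class}(ii), both $v$ and $w$ are $o(1)$-close to $\sigma_\xi$. So $\psi=\tilde K\varphi+o(\|\varphi\|)$.

Since $v$ and $w$ have the same parameters, $P\psi=0$. Hence $P\varphi=o(\|\varphi\|)$. By Lemma \ref{lm:tangent},
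$$\nabla J(v)=\nabla J(w)+\varphi-\psi=P\nabla J(w)+(1-\tilde K)P^\perp\varphi+o\big(\Gamma(w)+\|\varphi\|\big).$$
The two main terms on the right are orthogonal. The first has norm $(1-o(1))\Gamma(w)$, and the second has norm at least $(\gamma-o(1))\|\varphi\|$. This proves \eqref{pyth}.

For the last claim of the theorem, apply Lemma \ref{lm:struwe} and \eqref{pyth} when $\Gamma(v)$ is small. Otherwise use that $\dist(v,\mathcal A_k)$ is bounded in the given energy range.

\textbf{Step 2:} \emph{Optimality of $\gamma$.} Let $\eps\to0$, and choose $\xi$ with $\E(\xi)=o(\eps^2)$. Let $Y$ be a normalized eigenfunction with eigenvalue $1-\gamma$ for the bubble $U_1$. As in the proof of Lemma \ref{lm:gap}, we have $\tilde KY=(1-\gamma)Y+o(1)$ and $PY=o(1)$. The function $v:=\sigma_\xi+\eps Y$ is positive, and
$$\Gamma(v)=\eps\|(1-\tilde K)Y\|+o(\eps)=\gamma\eps+o(\eps).$$

Let $w:=w_{(\xi,1,\dots,1)}(0)$. By Theorem \ref{th:class}(ii), $\|w-\sigma_\xi\|=o(\eps)$. Suppose that $w'\in\mathcal A_k$ and $\|w'-v\|\le\eps$. By Lemmas \ref{lm:gap} and \ref{lm:tangent},
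$$(1-\gamma)\sca{w'-w,Y}=\sca{\hat w'-\hat w,Y}+o(\eps)=o(\eps).$$
Hence $\|v-w'\|\ge\sca{v-w',Y}=\eps-o(\eps)$. It follows that $\Gamma(v)\le(\gamma+o(1))\dist(v,\mathcal A_k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:track}]
Let $\theta:=\Pi(v(L))$ and $w:=w_\theta(\cdot-L)$. By Theorem \ref{th:class}(ii) and \eqref{past}, the solution $w$ stays in $\Nb_{o(1)}$ on $(-\infty,L]$, and $\|v(L)-w(L)\|=o(1)$ as $\delta\to0$.

We apply Lemma \ref{lm:cone} to $v$ and $w$, with the given $\kappa$. Since $P\psi(L)=0$, part (c) gives $F(L)\ge0$. By \eqref{back}, $F\ge0$ on $[1,L]$. Then part (a) gives $\|\psi(1)\|=o(1)$, and \eqref{psi} gives
$$\|\psi(\tau)\|\le e^{-\kappa(\tau-1)}\|\psi(1)\|\qquad\text{for }1\le\tau\le L.$$
As $\|\psi\|=\|v^p-w^p\|_{\dot H^{-s}}$, this is the claim for $\delta$ small.
\end{proof}

\end{document}
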